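# On Hodge loci of hypersurfaces and Murphy's law

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every singularity defined over $\mathbb Q$ occurs on the Hodge locus of one class on a smooth hypersurface of any given even dimension at least four, and, up to nilpotents, on the Hodge locus of one class on a smooth surface in $\mathbb P^3$. The loci for surfaces realize every stable birational type over $\overline{\mathbb Q}$, and every number field as a field of definition.

## 1. Introduction

When a smooth projective variety is deformed, a Hodge class on it usually stops being Hodge. The deformations along which it survives form its *Hodge locus*, called a *Noether–Lefschetz (NL) locus* in the case of surfaces. These loci are cut out by transcendental equations, but they are algebraic [CDK]. It is natural to ask how singular they can be.

Following Vakil [Va], a class of spaces satisfies *Murphy's law* if every singularity of finite type over $\mathbb Z$ occurs on one of them, up to smooth factors. In this paper we study the characteristic zero form of this law for the Hodge loci of smooth hypersurfaces.

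### 1.1. From quartic surfaces to the main results

For quartic surfaces and cubic fourfolds, the period map shows that Hodge loci are very well behaved:

- **(A)** The locus of one class on a quartic surface is smooth.
- **(B)** The common locus of two classes is smooth.
- **(C)** Every NL divisor is determined by lattice data and is defined over $\mathbb Q$.
- **(D)** The locus of a class on a cubic fourfold is smooth.

We show that each of these fails in a universal way in large degree. Let $Y$ be a scheme of finite type over $\mathbb Q$, and let $y\in Y(\mathbb C)$.

- **(a)** *Failure of (A).* In every large degree there is a smooth surface in $\mathbb P^3$ with a class whose reduced Hodge locus has the singularity type of $(Y_{\rm red},y)$. See Theorem 3.3.3.
- **(b)** *Failure of (B).* The same surface carries two classes whose common Hodge locus has the singularity type of $(Y,y)$, nilpotents included. See Theorem 3.2.2.
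- **(c)** *Failure of (C).* Every variety over $\overline{\mathbb Q}$ is stably birational to an NL locus of one class. Every number field is the field of definition of such a locus. See Theorem 3.4.2.
- **(d)** *Failure of (D).* In every even dimension at least four and every large degree, there is a smooth hypersurface with a class whose Hodge locus has the singularity type of $(Y,y)$, nilpotents included. See Theorem 4.2.2.

All the classes we use are algebraic.

### 1.2. Related works and open questions

Our starting point is Mnëv–Sturmfels universality, in the form for schemes given by Lee–Vakil [LV]. The strategy of passing a singularity from one deformation problem to another along smooth morphisms is Vakil's [Va].

The closest earlier results we know concern particular Hodge loci. Maclean [Ma] found nonreduced NL loci attached to two incident lines, and Kloosterman [Kl] studied the analogous loci for two linear spaces. Otwinowska [Ot] showed that, in large degree, Hodge loci of small codimension are explained by subvarieties of small degree. Lemma 3.3.1 is an elementary and effective statement in that spirit. For fields of definition of Hodge loci in general, see [KOU].

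Part (d) combines Vakil's theorem with the theory of semiregularity [Bl, BF, Pr]. That a subvariety becomes semiregular in a hypersurface of large degree is due to Dan–Kaur [DK]. We include a proof of the form we need.

Part (a) needs a different argument and is the main new point. We use two families of skew lines, with unions $C_1$ and $C_2$. The class $[C_1]+[C_2]$ is of no use, since it allows the intersection points to be smoothed. We show that the class $[C_1]-[C_2]$ forces every line to persist.

### 1.3. Further remarks

**Remark 1.3.1.** Part (a) falls short of the full Murphy's law. We do not control the nilpotents in the locus of a single class on a surface in $\mathbb P^3$, and we do not know whether every nonreduced type occurs there.

**Remark 1.3.2.** The loci in (c) are irreducible components of the locus of one fixed class. They are not maximal in the union of all NL loci, since their members contain lines.

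### 1.4. Table of notation and conventions

| Symbol | Description |
|---|---|
| $R_d$ | Forms of degree $d$ on the ambient projective space |
| $U_d$ | The open subset of $R_d$ defining smooth hypersurfaces |
| $V(\gamma)$ | The Hodge locus of $\gamma$, a germ in $U_d$ |
| $\Gamma$, $r$ | A bipartite graph and its number of vertices |
| $\mathcal C(\Gamma)$ | Configurations of lines with intersection graph $\Gamma$ |
| $C_1,C_2$ | The unions of the lines on the two sides of $\Gamma$ |
| $\mathcal F_d(\Gamma)$ | Pairs of a configuration and a form vanishing on it |
| $H$ | The hyperplane class |

Let $f\in U_d$ define a hypersurface $X$ of dimension $2m$, and let $\gamma\in H^{2m}(X,\mathbb Z)$ be a Hodge class. It extends to a flat section of the cohomology bundle $\mathcal H$ near $f$. The germ $V(\gamma)$ is the zero scheme of the image of this section in $\mathcal H/F^m\mathcal H$, see [Vo, Chapter 5].

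Two germs of complex spaces have the same *singularity type*, written $\sim$, if they become isomorphic after multiplying each by a smooth germ. By Artin approximation this can be checked on complete local rings. In particular, smooth morphisms of deformation functors preserve the type of their hulls. We write $(Y,y)$ for the germ of $Y_{\mathbb C}$ at $y$.

## 2. Some line combinatorics

### 2.1. Incidence schemes

An *incidence scheme* parametrizes distinct labeled points and distinct labeled lines in $\mathbb P^2$. The first four points are the standard projective frame. For each point and each line, it is prescribed whether or not they are incident.

**Theorem 2.1.1** ([LV, Main Theorem and Section 2.1]). *Let $Y$ be an affine scheme of finite type over $\mathbb Z$ and let $Q$ be a closed point. There are an incidence scheme $M$, with at least one marked line, and an open immersion $M\subset Y\times\mathbb A^s$ such that the image of $M$ in $Y$ contains $Q$.*

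These images are open and contain all closed points, so they cover $Y$. By spreading out, the statement therefore also holds for an affine scheme of finite type over $\mathbb Q$ and any of its complex points.

### 2.2. Lines in space

**Definition 2.2.1.** Let $\Gamma$ be a finite bipartite graph with $r$ vertices. The $\mathbb Q$-scheme $\mathcal C(\Gamma)\subset\mathrm{Gr}(2,4)^r$ parametrizes lines in $\mathbb P^3$, indexed by the vertices, subject to the following conditions.

1. The Plücker pairing of adjacent lines is zero. We impose this as an equation.
2. Adjacent lines are distinct, and nonadjacent lines are disjoint.

Since $\Gamma$ has no triangles, no three lines pass through a point. Thus $C=C_1\cup C_2$ is a nodal curve, and each $C_i$ is a union of skew lines.

**Definition 2.2.2.** A *rational tower* is a composite of open immersions and Zariski locally trivial fibrations whose fibers are smooth rational varieties over $\mathbb Q$.

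A rational tower is smooth. A nonempty rational tower over a variety $Y$ is birational to $Y\times\mathbb A^t$ for some $t$.

**Proposition 2.2.3.** *Let $Y$ be affine of finite type over $\mathbb Q$ and let $y\in Y(\mathbb C)$. There are a bipartite graph $\Gamma$ without nontrivial automorphisms, an open subscheme $\mathcal C^\circ\subset\mathcal C(\Gamma)$, and a rational tower $\mathcal C^\circ\to Y$ whose image contains $y$.*

*Proof.* See Section 5.1. ∎

## 3. Noether–Lefschetz loci

Throughout this section $\Gamma$ is a bipartite graph with $r$ vertices, and
$$d\ge 100r^4+2.$$

### 3.1. Surfaces containing a configuration

The ideal of a union of at most $r$ linear subspaces is $r$-regular [DS]. Hence, for $D\in\{C,C_1,C_2\}$,
$$\mathcal I_D(j)\text{ is globally generated and }H^1(\mathbb P^3,\mathcal I_D(j))=0\quad\text{for }j\ge r.\tag{1}$$

**Definition 3.1.1.** Let $\mathcal F_d(\Gamma)\subset\mathcal C(\Gamma)\times R_d$ be the closed subscheme on which the form vanishes along each of the lines.

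**Lemma 3.1.2.** *The scheme $\mathcal F_d(\Gamma)$ is a vector bundle over $\mathcal C(\Gamma)$. A general member of any fiber defines a smooth surface containing no lines besides those of the configuration.*

*Proof.* Over $\mathcal C(\Gamma)$, the two lines of an edge $e$ meet along a section $p_e$. Restricting to the lines and taking differences at the $p_e$ gives a complex of vector bundles with fibers
$$R_d\longrightarrow\bigoplus_L H^0(\mathcal O_L(d))\longrightarrow\bigoplus_e\mathcal O(d)|_{p_e}\longrightarrow0 .$$
The second map is surjective, since each line contains fewer than $r$ of the $p_e$. Its kernel is $H^0(\mathcal O_C(d))$, since $C$ is nodal. By (1), this is the image of the first map. So the complex is fiberwise exact at the last two terms. The kernel of the first map is therefore a subbundle, compatible with base change.

By (1) and Bertini's theorem, a general $f\in H^0(\mathcal I_C(d))$ defines a surface that is smooth away from $C$. On the smooth part of $C$, the differential $df$ is a general member of a generating space of sections of a rank two bundle on a curve, so it has no zeros. At each of the finitely many nodes, $C$ lies locally in a plane, so $df\ne0$ there as well.

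Let $\ell$ be a line not in the configuration. Some product of $r$ linear forms vanishes on $C$ but not on $\ell$. Thus containing $\ell$ imposes at least $d-r+1\ge5$ conditions on $H^0(\mathcal I_C(d))$. As lines form a family of dimension four, the last claim follows. ∎

From now on, $S$ is any smooth surface of degree $d$ containing a configuration in $\mathcal C(\Gamma)$, and $\gamma_i=[C_i]$. The sequence $0\to\mathcal O_{\mathbb P^3}(j-d)\to\mathcal I_{C_i}(j)\to\mathcal O_S(jH-C_i)\to0$ and (1) give
$$H^1(S,\mathcal O(jH-C_i))=0\quad\text{for }j\ge r.\tag{2}$$

**Lemma 3.1.3.** *If two effective divisors $E,E'$ on $S$ have a common component, then*
$$E\cdot E'\le\deg E\,\deg E'-(d-1).$$

*Proof.* Let $D\neq D'$ be integral curves on $S$ of degrees $e,e'$. A general cone over $D$ has degree $e$ and does not contain $D'$, so $D\cdot D'\le ee'$. Since $p_a(D)\le(e-1)(e-2)/2$, adjunction gives
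$$D^2=2p_a(D)-2-(d-4)e\le e^2-(d-1)e.$$
Now expand $E\cdot E'$ bilinearly. ∎

### 3.2. Two classes

For a family $\pi$ of surfaces we have $\mathcal H/F^1\mathcal H=R^2\pi_*\mathcal O$. By the exponential sequence, $V(\gamma)$ is therefore the largest subgerm over which the line bundle with class $\gamma$ extends. The extension is unique because $H^1(\mathcal O_S)=0$.

**Lemma 3.2.1.** *The projection to $R_d$ identifies the germ of $\mathcal F_d(\Gamma)$ with $V(\gamma_1)\cap V(\gamma_2)$.*

*Proof.* We compare points with values in an Artin local $\mathbb C$-algebra $A$. If all the lines deform inside $S_A$, then both $\mathcal O_S(C_i)$ extend.

Conversely, suppose that $\mathcal O_S(C_i)$ extends to $S_A$. Its degree on each line of $C_i$ is $2-d<0$, so $h^0(\mathcal O_S(C_i))=1$. By Serre duality and (2),
$$h^1(\mathcal O_S(C_i))=h^1(\mathcal O_S((d-4)H-C_i))=0.$$
Hence the section defining $C_i$ extends, uniquely up to a unit. Its zero scheme is the unique flat deformation of $C_i$ in $S_A$, and it is a disjoint union of lines over $A$.

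If both bundles extend, we obtain a deformation of every line. Adjacent lines meet transversally in $S$, so their deformations meet along a section of $S_A\to\operatorname{Spec}A$. Their Plücker pairing thus vanishes over $A$, and we have a unique $A$-point of $\mathcal F_d(\Gamma)$. ∎

**Theorem 3.2.2.** *Let $Y$ be of finite type over $\mathbb Q$ and let $y\in Y(\mathbb C)$. For all large $d$, there is a smooth surface $S\subset\mathbb P^3$ of degree $d$ with classes $\gamma_1,\gamma_2$ such that*
$$V(\gamma_1)\cap V(\gamma_2)\sim(Y,y).$$

*Proof.* We may assume that $Y$ is affine. Take $\Gamma$ from Proposition 2.2.3 and a configuration in $\mathcal C^\circ$ above $y$. Then apply Lemmas 3.1.2 and 3.2.1. ∎

### 3.3. One class

Put $\gamma=\gamma_1-\gamma_2$. We write $S_t$ for the surface defined by $t\in U_d$, and $t_0$ for the equation of $S$.

**Lemma 3.3.1.** *For every $t\in V(\gamma)$ close to $t_0$, we have $\gamma=[E_1(t)]-[E_2(t)]$ on $S_t$, where the $E_i(t)$ are effective divisors of degree at most $9r^2$ without common components.*

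*Proof.* See Section 5.2. ∎

**Proposition 3.3.2.** *The germs $V(\gamma)$ and $V(\gamma_1)\cap V(\gamma_2)$ have the same underlying set.*

*Proof.* One inclusion is clear. If the other fails, there is a sequence $t_n\to t_0$ in $V(\gamma)$ such that $\gamma_1$ is not Hodge on any $S_{t_n}$.

Effective cycles of bounded degree in $\mathbb P^3$ form a compact space. After passing to a subsequence, $E_i(t_n)$ converges to an effective divisor $E_i$ on $S$ of degree at most $9r^2$. The classes $[E_i(t_n)]$ are integral and converge to $[E_i]$, so they equal $[E_i]$ for large $n$. Consequently,
$$[E_1+C_2]=[E_2+C_1],\qquad E_1\cdot E_2\ge0 .$$

Remove the common part of $E_1+C_2$ and $E_2+C_1$. This leaves effective divisors $D,D'$ with the same class and no common components, so $D^2=D\cdot D'\ge0$. Their degrees are at most $10r^2$. If $D\ne0$, then Lemma 3.1.3 gives $D^2\le100r^4-(d-1)<0$. Hence $D=D'=0$, that is,
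$$E_1-C_1=E_2-C_2=:G.$$

Since $C_1$ and $C_2$ have no common components, $G$ is effective. If $G\neq0$, then $E_1$ and $E_2$ share a component, and Lemma 3.1.3 gives $E_1\cdot E_2<0$. Thus $G=0$ and $E_1=C_1$. So $\gamma_1=[E_1(t_n)]$ is Hodge on $S_{t_n}$ for large $n$, a contradiction. ∎

**Theorem 3.3.3.** *Let $Y$ be of finite type over $\mathbb Q$ and let $y\in Y(\mathbb C)$. For all large $d$, there is a smooth surface $S\subset\mathbb P^3$ of degree $d$ with a class $\gamma$ such that*
$$V(\gamma)_{\rm red}\sim(Y_{\rm red},y).$$

*Proof.* Reduction commutes with multiplication by a smooth germ. So this follows from Theorem 3.2.2 and Proposition 3.3.2. ∎

**Example 3.3.4.** The sign in $\gamma$ matters already for a graph with one edge. For two incident lines $L,L'$, the locus $V([L]+[L'])$ contains surfaces on which $L\cup L'$ has become a smooth conic. On $V([L]-[L'])_{\rm red}$ both lines persist.

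### 3.4. Birational types and fields of definition

**Definition 3.4.1.** An *NL variety* is an irreducible closed subvariety $N\subset U_d$ whose germ at some point is $V(\gamma)_{\rm red}$ for a single class $\gamma$.

**Theorem 3.4.2.** *We have the following.*

1. *Let $Y$ be a geometrically integral variety over a number field $K\subset\mathbb C$. For all large $d$, there is an NL variety $N\subset U_d$, defined over $K$, that is birational over $\mathbb C$ to $Y\times\mathbb A^t$ for some $t$.*
2. *Every number field $K\subset\mathbb C$ is the minimal field of definition of an NL variety in $U_d$, for all large $d$.*

*Proof.* *Part 1.* Shrink $Y$ so that it is smooth and affine, and regard it as a $\mathbb Q$-scheme. Take $\Gamma$ and $\mathcal C^\circ$ from Proposition 2.2.3. Let $\mathcal F^\circ\subset\mathcal F_d(\Gamma)$ be the open set of smooth surfaces over $\mathcal C^\circ$. By Lemma 3.1.2 it is a nonempty rational tower over $Y$. It is therefore a smooth, geometrically integral $K$-variety birational to $Y\times\mathbb A^t$.

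Let $N$ be the closure of its image in $U_d\times_{\mathbb Q}K$. By Lemma 3.1.2, a general surface in the image determines the set of lines of its configuration. It also determines their labels, because $\Gamma$ has no nontrivial automorphisms. So $\mathcal F^\circ\to N$ is generically injective, hence birational. At a general complex point, the germ of $N$ is thus the image of the germ of $\mathcal F^\circ$. This equals $V(\gamma)_{\rm red}$ by Lemma 3.2.1 and Proposition 3.3.2.

*Part 2.* Write $K=\mathbb Q(j)$, and apply Part 1 to an elliptic curve $Y/K$ with invariant $j$. If $\sigma\in\mathrm{Aut}(\mathbb C)$ preserves $N$, then $Y^\sigma$ and $Y$ are stably birational. Comparing Albanese varieties gives $Y^\sigma\cong Y$, so $\sigma(j)=j$. Hence the stabilizer of $N$ is exactly $\mathrm{Aut}(\mathbb C/K)$. ∎

**Corollary 3.4.3.** *No nontrivial element of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ preserves all the NL varieties defined over $\overline{\mathbb Q}$.* ∎

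## 4. Hodge loci in higher dimension

### 4.1. Semiregular subvarieties

Let $Z$ be a smooth subvariety of dimension $m$ in a smooth projective variety $X$ of dimension $2m$, with normal bundle $\mathcal N$. Bloch's *semiregularity map*
$$\tau\colon H^1(Z,\mathcal N)\longrightarrow H^{m+1}(X,\Omega_X^{m-1})$$
is the Serre dual of the restriction map $H^{m-1}(X,\Omega^{m+1}_X)\to H^{m-1}(Z,\omega_Z\otimes\mathcal N^*)$. We call $Z$ *semiregular* if $\tau$ is injective.

The following was proved in [Bl] and [BF] under restrictions on the base, and in [Pr] in general.

**Theorem 4.1.1.** *Let $A\to B$ be a surjection of Artin local $\mathbb C$-algebras whose kernel $J$ is killed by $\mathfrak m_A$. Let $X_A$ be a smooth projective deformation of $X$, and let $Z_B\subset X_B$ be a deformation of $Z$. Let $o\in H^1(Z,\mathcal N)\otimes J$ be the obstruction to lifting $Z_B$ to $X_A$. The flat extension of $[Z]$ lies in $F^mH^{2m}_{\rm dR}(X_A/A)$ if and only if $(\tau\otimes\mathrm{id}_J)(o)=0$.*

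**Lemma 4.1.2** (cf. [DK]). *Let $Z\subset\mathbb P^{2m+1}$ be smooth and connected of dimension $m$. For all large $d$, a general hypersurface $X$ of degree $d$ containing $Z$ is smooth, and $Z$ is semiregular in $X$.*

*Proof.* See Section 5.3. ∎

**Proposition 4.1.3.** *In the situation of Lemma 4.1.2, and for $d$ large, $V([Z])\sim(\mathrm{Hilb}(\mathbb P^{2m+1}),Z)$.*

*Proof.* Let $\mathcal D$ be the functor of deformations of the pair $(Z,f)$, where $f$ is an equation of $X$ and is required to vanish on $Z$. The morphism $\mathcal D\to\mathrm{Hilb}$ is smooth, since $H^1(\mathcal I_Z(d))=0$.

By the "if" part of Theorem 4.1.1, the morphism $\mathcal D\to U_d$ factors through $V([Z])$. Given an $A$-point of $V([Z])$ and a lift to $\mathcal D(B)$, the "only if" part and the injectivity of $\tau$ show that $o=0$. So $\mathcal D\to V([Z])$ is smooth as well. ∎

### 4.2. Murphy's law

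By [Va, Main Theorem, M2a and M3a], for every $m\ge2$ and every $(Y,y)$ there is a smooth projective $m$-fold $Z$ with very ample canonical bundle whose versal deformation space has the singularity type of $(Y,y)$.

**Lemma 4.2.1.** *Embed such a $Z$ in $\mathbb P^{2m+1}$ by $2m+2$ general sections of $\omega_Z^{2}$. The morphism from embedded deformations of $Z$ to abstract deformations is smooth.*

*Proof.* Let $A\to B$ be as above, let $Z_A$ be an abstract deformation, and suppose that $Z_B$ is embedded. The line bundle $\mathcal O_{Z_B}(1)\otimes\omega_{Z_B/B}^{-2}$ is trivial on $Z$, so it is the exponential of a class in $H^1(\mathfrak m_B\mathcal O_{Z_B})$.

The modules $H^i(\mathcal O_{Z_A})$ are free and commute with base change [De, Théorème 5.5]. So this class lifts to $H^1(\mathfrak m_A\mathcal O_{Z_A})$, and $\mathcal O_{Z_B}(1)$ lifts to $Z_A$. Its sections lift because $H^1(Z,\omega_Z^2)=0$ by Kodaira vanishing. The lifted sections embed $Z_A$. ∎

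**Theorem 4.2.2.** *Let $m\geq2$, let $Y$ be of finite type over $\mathbb Q$ and let $y\in Y(\mathbb C)$. For all large $d$, there are a smooth hypersurface $X\subset\mathbb P^{2m+1}$ of degree $d$ and a smooth $m$-fold $Z\subset X$ such that*
$$V([Z])\sim(Y,y).$$

*Proof.* Combine Vakil's theorem, Lemma 4.2.1 and Proposition 4.1.3. ∎

**Example 4.2.3.** Taking $Y=\operatorname{Spec}\mathbb Q[x]/(x^k)$ gives, for every $k$, a Hodge locus of fourfolds in $\mathbb P^5$ with smooth reduction and multiplicity $k$.

## 5. Appendix: The remaining proofs

### 5.1. Proof of Proposition 2.2.3

We regard lines as rank two subbundles of a free module $W$ of rank four.

*Step 1: attaching a line.* Let $\ell,\ell'$ be lines over a base that are distinct in every fiber. The map $\ell'\to W/\ell$ has rank at least one everywhere, and its determinant is the Plücker pairing. So the pairing vanishes if and only if $\ell\cap\ell'$ is a subbundle of rank one.

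Choosing $\ell'$ adjacent to $\ell$ therefore amounts to choosing a point of $\ell$ and a line through it other than $\ell$. This is a rational tower over the base.

*Step 2: a frame.* Let $F$ be the configuration scheme of the path $a'-b-a-b'$. By Step 1 it is a smooth rational variety. On a dense open subset $F^\circ$, choose generators $e_1,e_2,e_3$ of $a\cap b$, $a'\cap b$ and $a\cap b'$.

We have $W=b\oplus b'$. Since $a'$ misses $b'$, it contains a unique vector $e_1+e_4$ with $e_4\in b'$. Since $a'$ misses $a$, the $e_i$ form a basis. Thus
$$a=\langle e_1,e_3\rangle,\quad a'=\langle e_2,e_1+e_4\rangle,\quad b=\langle e_1,e_2\rangle,\quad b'=\langle e_3,e_4\rangle.$$

*Step 3: a plane.* By Step 1, over any base the lines that meet $b,b'$ and miss $a$, and the lines that meet $a,a'$ and miss $b$, are uniquely of the respective forms
$$L(x,y)=\langle e_2+xe_1,\ e_4+ye_3\rangle,\qquad L'(u,v)=\langle e_3-ve_1,\ e_1+e_4+ue_2\rangle .$$
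Modulo $L(x,y)$, the generators of $L'(u,v)$ become $-ve_1+e_3$ and $(1-ux)e_1-ye_3$. Hence, up to sign, the Plücker pairing of the two lines is
$$ux+vy-1 .$$

Let $M$ be an incidence scheme for the given complex point of $Y$, as in Section 2.1. Define a bipartite graph $\Gamma_0$ by adding to the frame:

- a vertex for each marked point, joined to $b$ and $b'$;
- a vertex for each marked line, joined to $a$ and $a'$;
- an edge for each prescribed incidence.

The part of $\mathcal C(\Gamma_0)$ over $F^\circ$ is $F^\circ\times\mathcal A$. Here $\mathcal A$ parametrizes points $(x_i,y_i)$ and lines $u_jx+v_jy=1$ in $\mathbb A^2$ with the incidences and nonincidences of $M$, subject to the remaining disjointness conditions. These say that each of the four lists $(x_i)$, $(y_i)$, $(u_j)$, $(v_j)$ consists of distinct nonzero elements.

Let $\mathcal A^\circ\subset\mathcal A$ be the open set where the first four points form a projective frame. Moving them to the standard frame identifies $\mathcal A^\circ$ with an open subscheme of $M\times\mathrm{PGL}_3$. It surjects onto $M$, because a general projective transformation of any configuration satisfies the conditions above. So $F^\circ\times\mathcal A^\circ\to M\to Y$ is a rational tower whose image contains the given point.

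*Step 4: removing automorphisms.* To every vertex of $\Gamma_0$ attach a path by one of its ends, using paths of pairwise different positive lengths. Call the result $\Gamma$. It is again bipartite.

Every vertex of $\Gamma_0$ has valency at least two in $\Gamma_0$, so these are exactly the vertices of valency at least three in $\Gamma$. They are distinguished by the lengths of their paths. Hence $\Gamma$ has no nontrivial automorphisms.

Let $\mathcal C^\circ\subset\mathcal C(\Gamma)$ be the preimage of $F^\circ\times\mathcal A^\circ$. It is obtained by applying Step 1 repeatedly and imposing open conditions. A general line meeting a given line misses any finite set of other lines. So $\mathcal C^\circ\to F^\circ\times\mathcal A^\circ$ is a surjective rational tower. ∎

### 5.2. Proof of Lemma 3.3.1

Put $k=3r$ and $\nu=C_1\cdot C_2\le r^2/4$. Let $\mathcal L=\mathcal O_S(C_1-C_2)$, and let $\mathcal L_t$ be its extension to $S_t$ for $t\in V(\gamma)$.

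**Lemma 5.2.1.** *For $t$ close to $t_0$, both $h^0(\mathcal L_t(k))$ and $h^0(\mathcal L_t^{-1}(k))$ are greater than $\dim R_{k-1}$.*

*Proof.* By symmetry it suffices to treat $\mathcal L_t$. On $S$ we have
$$h^0(\mathcal L(k))\ge h^0(\mathcal I_{C_2}(k))\ge\dim R_k-r(k+1).$$

Put $j=d-4-k\geq r$. By Serre duality, $h^1(\mathcal L(k))=h^1(\mathcal O_S(jH+C_2-C_1))$. By Serre duality and (2), $H^1(\mathcal O_S(jH+C_2))=0$. So $h^1(\mathcal L(k))$ is the dimension of the cokernel of
$$H^0(\mathcal O_S(jH+C_2))\longrightarrow H^0(\mathcal O_{C_1}(jH+C_2)).$$
By (1), the image contains $H^0(\mathcal O_{C_1}(j))$, which has codimension $\nu$. Hence $h^1(\mathcal L(k))\le\nu$.

Near $t_0$, the cohomology of the bundles $\mathcal L_t(k)$ is computed by a complex of free modules of ranks $h^i(\mathcal L(k))$. Therefore
$$h^0(\mathcal L_t(k))\ge h^0(\mathcal L(k))-h^1(\mathcal L(k))\ge\dim R_k-r(k+1)-\nu .$$
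Finally,
$$\dim R_k-\dim R_{k-1}=\tfrac12(9r^2+9r+2)>3r^2+r+\tfrac14r^2\ge r(k+1)+\nu.\qquad∎$$

Fix such a $t$, and put $P=H^0(\mathcal L_t(k))$ and $Q=H^0(\mathcal L_t^{-1}(k))$.

**Lemma 5.2.2.** *There are injective linear maps $\alpha\colon P\to R_k$ and $\beta\colon Q\to R_k$ such that $pq=\alpha(p)\beta(q)$ on $S_t$ for all $p\in P$ and $q\in Q$. Neither $\alpha(P)$ nor $\beta(Q)$ has a nonconstant common factor.*

*Proof.* Since $2k<d$, the product $pq$ is the restriction of a unique form $\Phi(p,q)\in R_{2k}$. The map $\Phi$ is bilinear, and it is nonzero whenever $p$ and $q$ are. The identity
$$\Phi(p,q)\,\Phi(p',q')=\Phi(p,q')\,\Phi(p',q)$$
holds on $S_t$. Since $4k<d$, it holds in the polynomial ring.

Fix nonzero $p_0\in P$ and $q_0\in Q$. Write $\Phi(p,q_0)=g\,\alpha(p)$, where $g$ is the greatest common divisor of $\Phi(P,q_0)$. Then
$$\alpha(p_0)\,\Phi(p,q)=\alpha(p)\,\Phi(p_0,q).$$
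The forms $\alpha(p)$ have no common factor, so $\alpha(p_0)$ divides $\Phi(p_0,q)$. Calling the quotient $\beta(q)$, we get $\Phi(p,q)=\alpha(p)\beta(q)$.

Both $\alpha$ and $\beta$ are injective. By Lemma 5.2.1, each takes values in forms of degree at least $k$. The two degrees add up to $2k$, so both equal $k$. A nonconstant common factor would give $\dim P\le\dim R_{k-1}$ or $\dim Q\le\dim R_{k-1}$, which Lemma 5.2.1 excludes. ∎

By Lemma 5.2.2, the rational section $s=p/\alpha(p)=\beta(q)/q$ of $\mathcal L_t$ does not depend on the choice of nonzero $p$ and $q$. Write
$$\operatorname{div}(s)=E_1(t)-E_2(t)$$
with effective divisors having no common components. Then $\gamma=[E_1(t)]-[E_2(t)]$.

The sections $\alpha(p)s$ are regular, so the subscheme $E_2(t)$ lies on every surface $\alpha(p)=0$. Two general such surfaces have no common component, so $\deg E_2(t)\le k^2=9r^2$. The same argument with the sections $\beta(q)/s$ bounds the degree of $E_1(t)$. ∎

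### 5.3. Proof of Lemma 4.1.2

Write $\mathbb P=\mathbb P^{2m+1}$, and let $\mathcal M$ be the normal bundle of $Z$ in $\mathbb P$. Fix $d_0$ such that $\mathcal I_Z(d_0)$ is globally generated, and let $f\in H^0(\mathcal I_Z(d))$ be general.

The section $df$ of the rank $m+1$ bundle $\mathcal M^*(d)$ has no zeros on $Z$. Together with Bertini's theorem, this shows that $X$ is smooth. Moreover, $\mathcal N=\ker(df\colon\mathcal M\to\mathcal O_Z(d))$.

It remains to show that both arrows in
$$H^{m-1}(X,\Omega_X^{m+1})\to H^{m-1}(Z,\Omega_X^{m+1}|_Z)\to H^{m-1}(Z,\omega_Z\otimes\mathcal N^*)$$
are surjective.

*The first arrow.* Wedging with $df$ gives an exact sequence of vector bundles
$$0\to\Omega_X^{m+1}\to\Omega_{\mathbb P}^{m+2}(d)|_X\to\Omega_{\mathbb P}^{m+3}(2d)|_X\to\dots\to\Omega_{\mathbb P}^{2m+1}(md)|_X\to0,$$
which remains exact on $Z$. For large $d$, the restrictions to $Z$ of all terms but the first have no higher cohomology. So the iterated connecting map
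$$H^0(Z,\mathcal O(md-2m-2))\longrightarrow H^{m-1}(Z,\Omega_X^{m+1}|_Z)$$
is surjective. For large $d$, every section on the left extends to $X$. Since connecting maps commute with restriction, the first arrow is surjective.

*The second arrow.* The kernel of the surjection $\Omega_X^{m+1}|_Z\to\omega_Z\otimes\mathcal N^*$ has a filtration with quotients $\Omega_Z^{m+1-j}\otimes\Lambda^j\mathcal N^*$, for $2\le j\le m$. It is enough to show that these have no $H^m$. By Serre duality, we need
$$H^0(Z,\Omega_Z^{j-1}\otimes\Lambda^j\mathcal N)=0 .$$

This group is the kernel of contraction with $df$ on
$$W_j=H^0(Z,\Omega_Z^{j-1}\otimes\Lambda^j\mathcal M),$$
and $W_j$ does not depend on $d$. Given $0\ne w\in W_j$, choose $g\in H^0(\mathcal I_Z(d_0))$ with $\iota_{dg}w\ne0$. For $h\in R_{d-d_0}$ we have $\iota_{d(hg)}w=h\,\iota_{dg}w$ on $Z$.

So the equation $\iota_{df}w=0$ imposes at least $\dim(R_{d-d_0}|_Z)$ linear conditions on $f$. For large $d$ this exceeds $\dim W_j$, and a general $f$ then annihilates no nonzero $w$. ∎
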